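# Isotrivial Lagrangian fibrations and complex reflection groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a projective hyper-Kähler manifold with an isotrivial Lagrangian fibration over $\mathbb P^n$. If the fibration has a rational section, we show that $X$ is birational to the Hilbert scheme of an isotrivial elliptic K3 surface or to a generalized Kummer variety. Kim, Laza and Martin had obtained this for one of their two types of isotrivial fibration. For $n\ne3,4$ we reach the same conclusion without a section. We also show that O'Grady's manifolds carry no such fibration.

## 1. Introduction

Lagrangian fibrations play for hyper-Kähler manifolds the part that elliptic fibrations play for K3 surfaces. By a theorem of Bakker [Ba], their smooth fibres either have maximal variation or are all isomorphic. In the second case the fibration is called *isotrivial*. Two constructions are known: the Hilbert scheme $S^{[n]}$ of a K3 surface with an isotrivial genus one fibration, and the generalized Kummer variety $K_n(J)$ of an abelian surface fibred over an elliptic curve.

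The general study was begun by Kim, Laza and Martin [KLM]. The monodromy of an isotrivial fibration is a finite group $G$, which defines a Galois cover $Z$ of the base. They distinguish type A, where $Z$ is birationally an abelian variety, from type B, where it is of general type. They prove that a fibration of type A with a rational section is birational to one of the two examples.

Several questions remain. What are the fibrations of type B? What happens without a section? Can O'Grady's manifolds, or new manifolds, be obtained in this way?

We address these questions for fibrations over $\mathbb P^n$. (The base is $\mathbb P^n$ whenever it is smooth [Hw], and always if $n=2$ [HX].) Our main result, Theorem 7.1, says that **an isotrivial Lagrangian fibration of a projective hyper-Kähler manifold over $\mathbb P^n$ is birational to one of the two examples, provided that it has a rational section or that $n\neq3,4$.** One case stays open: fibrations with no rational section and with monodromy $G_{25}$, $G_{26}$ or $G_{32}$. We show that these cannot occur on a manifold of any known deformation type.

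We follow the point of view of Achar and Aubert [AA], who study a complex reflection group together with a root lattice $L\subset V$ through the stabilizers of points of $V/L$. They compute these stabilizers by sorting coordinates into blocks, and observe that they need not be reflection groups. Here $V/L$ is the fibre and the reflection group is the monodromy. A stabilizer that is not generated by reflections obstructs smoothness, and this determines the lattice for the infinite families. For the exceptional groups we compute the Riemann–Roch polynomial from the root lattice. Its use in classification goes back to [DHMV] and [De].

Section 2 describes the monodromy and the general singular fibres. The two obstructions occupy Sections 3 and 4. We apply them to the imprimitive groups in Section 5 and to the other groups in Section 6. Section 7 contains the classification.

## 2. Monodromy and singular fibres

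Throughout, $X$ is a projective hyper-Kähler manifold of dimension $2n\ge4$. Thus $X$ is simply connected and $H^0(X,\Omega^2)$ is spanned by a symplectic form $\sigma$. We fix a Lagrangian fibration $\pi:X\to B=\mathbb P^n$ whose smooth fibres are isomorphic to $F=V/L$. Every component of every fibre is Lagrangian [Ma]. In particular, a prime divisor of $X$ that does not dominate $B$ maps onto a divisor. For reflection groups we refer to [LT].

### 2.1. The monodromy

Let $B^\circ$ be the complement of a sufficiently large hypersurface. The monodromy over $B^\circ$ preserves a polarization of $F$, so it is a finite group $G\subset \mathrm{GL}(V)$ preserving $L$.

Over $B^\circ$, the variety $X$ is a torsor under the corresponding abelian scheme. It has a multisection, so it comes from a torsor under a torsion subgroup. It is therefore the flat bundle given by a homomorphism
$$\phi:\pi_1(B^\circ)\to F\rtimes G$$
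with finite image $\Gamma$. If $\pi$ has a rational section, we take $\Gamma=G$.

Let $Z'\to Z\to B$ be the normal covers of $B$ with groups $\Gamma$ and $G$, and let $\tilde Z'\to\tilde Z$ be equivariant resolutions. Then $X$ is birational to $(Z'\times F)/\Gamma$. Let $w_1,\dots,w_n$ be linear coordinates on $V$.

**Lemma 2.1** (cf. [KLM]). *The pull-back of $\sigma$ to $\tilde Z'\times F$ is $\sum\omega_i\wedge dw_i$, where $\omega=(\omega_i)$ is an equivariant holomorphic $1$-form on $\tilde Z$ with values in $V^*$. The group $G$ is irreducible.*

*Proof.* The component in $H^0(F,\Omega^2)$ vanishes because the fibres are Lagrangian. The component in $H^0(\tilde Z',\Omega^2)$ is invariant, so it descends to $B$ and vanishes too. Translations fix the $dw_i$, so the $\omega_i$ descend to $\tilde Z$. A decomposition of the $G$-module $V$ would split $\sigma$ into two independent invariant forms, and both would descend to $X$. ∎

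We fix a $G$-invariant polarization $\theta$ of $F$. It is unique up to a scalar. Put $\chi=\theta^n/n!$.

**Lemma 2.2.** *At each $z\in Z$ there is a holomorphic germ $\zeta:(Z,z)\to(V^*,0)$ with $d\zeta=\omega$. It is finite and $G_z$-equivariant.*

*Proof.* Let $Y$ be a component of the fibre of $\tilde Z$ over $z$, and let $Y'\subset\tilde Z'$ dominate $Y$. The graph of $\tilde Z'\times F\dashrightarrow X$ contains a subvariety dominating $Y'\times F$. This subvariety maps into a fibre of $\pi$, so $\sigma$ vanishes on it. Hence $\omega|_Y=0$. The local primitives of $\omega$ that vanish on the fibre over $z$ therefore glue. They descend to $Z$ by normality, and equivariance follows from uniqueness.

The form $\eta=i\partial\bar\partial|\zeta|^2$ has a $G$-invariant class in $H^2(Z,\mathbb R)$. This class is a multiple of the pull-back of the hyperplane class, and it is nonzero because $\int_Z\eta^n>0$. So $\int_Y\eta^{\dim Y}\neq0$ for every subvariety $Y\subset Z$. It follows that $\omega$ is injective on the tangent spaces of a Zariski open subset of $Y$. If $\zeta^{-1}(0)$ contained a germ of a curve, its Zariski closure would contradict this. ∎

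### 2.2. The general singular fibres

The following makes explicit, in our situation, the description of Hwang and Oguiso [HO]. We write $\Delta$ for a disc.

**Proposition 2.3.** *Let $D\subset B$ be a prime divisor, $U$ a small polydisc around a general point of $D$, and $\gamma$ a meridian of $D$. Let $s$ be the linear part of $\phi(\gamma)$, and $m$ its order.*

1. *If $s=1$, then $\phi(\gamma)=1$, and over $U$ the map $\pi$ is smooth and $\zeta$ is unramified.*
2. *Otherwise $s$ is a reflection, and $\zeta$ has ramification index $j<m$ over $D$. Put $\beta=j/m$, $E=(1-s)F$ and $A=(F^s)^0$. Let $\nu$ be the order of the translation of $F/E$ induced by $\phi(\gamma)$. Then $\pi^*D$ is divisible by $\nu$, and there is an étale cover*
$$S\times\Delta^{n-1}\times A\to\pi^{-1}(U)$$
*of degree $\nu\,|E\cap A|$. Here $S$ is a symplectic surface fibred over a disc with general fibre $E$. Its central fibre is not multiple and has Euler number $\epsilon=12(1-\nu\beta)$.*

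*Proof.* We use the fact that a meromorphic map from a manifold to a torus is holomorphic.

If $s=1$, then $\phi(\gamma)$ is a translation $\tau$, and we obtain a map $\pi^{-1}(U)\to V^*\times F/\langle\tau\rangle$. It is étale because $\sigma=\sum d\zeta_i\wedge dw_i$ is nondegenerate. So $\zeta$ is unramified, and $\pi^{-1}(U)\to U\times F/\langle\tau\rangle$ is finite étale. The preimage of $U\times0$ is then a trivial cover of $U$, so $\tau=0$.

Let $s\ne1$. The element $s$ fixes a divisor of $Z$ pointwise, and $\zeta$ embeds this divisor near a general point. Thus $s$ is a reflection. Choose the coordinates $w_i$ so that $s$ scales $w_1$ and fixes the others. There are local coordinates $t,\zeta_2,\dots,\zeta_n$ on $Z$ with $\zeta_1=t^j$, and $j$ is prime to $m$. We use $u=t^m,\zeta_2,\dots,\zeta_n$ as coordinates on $U$.

Let $A'$ be the quotient of $F/E$ by the translation induced by $\phi(\gamma)$. We have a holomorphic map $\pi^{-1}(U)\to\Delta^{n-1}\times A'$. The vector fields $\sigma$-dual to $d\zeta_i$ and $dw_i$, for $i\geq2$, are holomorphic. They commute, preserve $u$, and project to a frame of the target. So the map is a submersion. If $S$ is a fibre, the flows give the stated cover, whose degree is that of $A\to A'$.

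The form $d\zeta_1\wedge dw_1$ is symplectic on $S$. A general fibre of $u|_S$ consists of $\nu$ translates of $E$, which the monodromy permutes cyclically. Hence $v=u^{1/\nu}$ is holomorphic on $S$ and is an elliptic fibration. Since $K_S$ is trivial, this fibration is relatively minimal and has no multiple fibre.

Its modulus is constant. By Kodaira's classification, the periods of $\sigma|_S/dv$ grow like $|v|^{-\epsilon/12}$. These periods are constant multiples of $d\zeta_1/dv$, and $\zeta_1=v^{\nu\beta}$. Thus $\nu\beta=1-\epsilon/12$, and in particular $j<m$. ∎

Let $\mathcal D$ be the set of prime divisors with $s\ne1$. We index the objects above by $D\in\mathcal D$, and we put $\ell_D=\theta\cdot E_D$. Note that if $\nu_D=1$, then $\phi(\gamma)$ has a fixed point on $F$, and so has order $m_D$.

For a $G$-orbit $\mathcal O$ of reflecting hyperplanes, define the *weight*
$$\kappa_{\mathcal O}=\sum(1-\beta_D)\deg D,$$
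the sum being over those $D$ for which the hyperplane of $s_D$ lies in $\mathcal O$.

**Lemma 2.4.** *The group $G$ is a reflection group. Each of its reflections is a product of conjugates of the $s_D$ that have the same hyperplane as it does. The weights are positive integers with sum $n+1$.*

*Proof.* Meridians generate $\pi_1(B^\circ)$, so the conjugates of the $s_D$ generate $G$. For each $\mathcal O$ there is a character of $G$ equal to $\det$ on the reflections belonging to $\mathcal O$ and trivial on the others. Its image is generated by the corresponding $\det s_D$. This gives the second assertion and the positivity.

The meridians on a general line have product $1$, and $\det s_D=\exp(\pm2\pi i\beta_D)$ with a fixed sign. So the weights are integers. Finally, $(\omega_1\wedge\dots\wedge\omega_n)^{|G|}$ descends to a rational pluricanonical form on $B$ with divisor $|G|\sum(\beta_D-1)D$. Taking degrees gives the sum. ∎

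**Lemma 2.5.** *A connected normal finite cover of $B$ is trivial if it is branched only along $\mathcal D$, with indices dividing the $\nu_D$. In particular, $\nu_D=1$ if $m_D=2$ and $\deg D$ is even.*

*Proof.* The normalized pull-back of the cover to $X$ is connected and étale in codimension one. By purity it is étale, hence trivial. If $m_D=2$, then $\beta_D=1/2$ and $\nu_D\le2$. Apply the first assertion to the double cover branched along $D$. ∎

## 3. The Riemann–Roch polynomial

Let $h$ be the pull-back of the hyperplane class. By Fujiki's relation, there is a multiple $x$ of the Beauville–Bogomolov form such that
$$x(\alpha+kh)=x(\alpha)+ak\qquad\text{whenever }\alpha|_F=a\theta .$$
We use three known facts.

**(R1)** There is a polynomial $P$ of degree $n$ with $\int_X\mathrm{td}(X)\exp\alpha=P(x(\alpha))$ [Hu]. It satisfies $P(0)=n+1$. If $-\rho$ is the mean of its roots, then $P(-\rho-y)=(-1)^nP(-\rho+y)$. This symmetry follows from the expression of $P$ by Chebyshev polynomials in [Ni]; see also [De].

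**(R2)** The integral $\int_X\sqrt{\mathrm{td}(X)}\exp\alpha$ is a constant times the $n$-th power of a linear polynomial in $x(\alpha)$ [HS, Ni].

**(R3)** If $n=2$, then $\int_X\sqrt{\mathrm{td}(X)}=(992-4b_2+b_3)/1152$ and $b_2\le23$ [Gu].

The next formula is an isotrivial counterpart of Sawon's formula for the degree of the discriminant [Sa].

**Proposition 3.1.** *The leading coefficient of $P$ is $\chi/n!$, and*
$$\rho=\sum_{D\in\mathcal D}\Bigl(\frac1{\nu_D}-\beta_D\Bigr)\frac{\deg D}{\ell_D},\qquad \chi\rho^n=2^nn!\int_X\sqrt{\mathrm{td}(X)} .$$
*In particular $0\le\rho\le\sum\kappa_{\mathcal O}/\ell_{\mathcal O}$, with equality on the right if all $\nu_D=1$.*

*Proof.* Take a rational class $\alpha$ with $\alpha|_F=\theta$. In (R1) for $\alpha+kh$, compare the highest powers of $k$ in each homogeneous part. The two top coefficients of $P$ are found to be
$$\frac{\chi}{n!}\qquad\text{and}\qquad\frac{c_2(X)\,\alpha^{n-1}h^{n-1}}{12\,((n-1)!)^2}.$$

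We compute the second on the preimage of a general line. There, bundles pulled back from $B$ have $\mathrm{ch}_2=0$. So $c_2(X)$ is $\mathrm{ch}_2$ of the complex
$$\pi^*\Omega_B\to T_X\to\pi^*T_B,$$
whose first map is defined by $\sigma$. This complex is exact along the smooth fibres, so its Chern character localizes on the singular ones.

On the cover of Proposition 2.3, it is the sum of an exact complex and the Koszul complex of the Hamiltonian vector field of $u$ on $S$. That field is tangent to the fibres, so its total index is $\epsilon$ by Poincaré–Hopf. The contribution of a singular fibre is therefore $\epsilon\,(\theta^{n-1}\cdot A)/(\nu|E\cap A|)$. Since $E$ and $A$ are orthogonal,
$$\frac{\theta^{n-1}\cdot A}{|E\cap A|}=\frac{(n-1)!\,\chi}{\ell}.\tag{1}$$
This gives $\rho$. The degree four term of $\sqrt{\mathrm{td}}$ is half that of $\mathrm{td}$, so the polynomial in (R2) is $\frac{\chi}{n!}(x+\rho/2)^n$. ∎

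**Lemma 3.2.** *Let $\mathcal O$ be an orbit whose reflections have order $2$, and suppose that $\nu_D=1$ for its divisors. Then $X$ has a divisor $M$ with $x(M)=-2\kappa_{\mathcal O}/\ell_{\mathcal O}$.*

*Proof.* These divisors have total degree $2\kappa_{\mathcal O}$, and their surfaces $S$ have a fibre of type $I_0^*$. Let $M$ be the reduced divisor swept out by the central $(-2)$-curves. By (1),
$$M^2\alpha^{n-1}h^{n-1}=-4\kappa_{\mathcal O}(n-1)!\,\chi/\ell_{\mathcal O}.$$
We have $M|_F=0$. Now compare the coefficients of $k^{n-1}t^2$ in
$$\frac{(\alpha+kh+tM)^{2n}}{(2n)!}=\frac\chi{n!}\,x(\alpha+kh+tM)^n.\qquad∎$$

Let $r_1,\dots,r_n$ be independent unit roots of $G$, and let $E_i\subset F$ be the corresponding elliptic curves, of degrees $\ell_i$. The isogeny $\prod E_i\to F$ gives
$$\chi\le\ell_1\cdots\ell_n\det(\langle r_i,r_j\rangle).\tag{2}$$

**Corollary 3.3.** *Let $n=2$. Then $G$ is imprimitive and is not $G(4,2,2)$. If $G=G(e,p,2)$ with $e\in\{3,4,6\}$ and $e/p\ge3$, then the non-diagonal reflections have total weight $1$.*

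*Proof.* Put $a_{\mathcal O}=\sqrt\chi/\ell_{\mathcal O}$. By (R3) and Proposition 3.1,
$$\sum\kappa_{\mathcal O}a_{\mathcal O}\ge\tfrac52 .$$
By (2), two distinct root lines at an angle $\vartheta$ satisfy $aa'\le\sin^2\vartheta$.

If $G$ is primitive, every orbit has at least four lines. Among four lines in $\mathbb C^2$, two have $\sin^2\vartheta\le2/3$. The sum is then at most $3\sqrt{2/3}<5/2$.

For $G(e,p,2)$, suppose that the diagonal orbit has weight $1$. Write $a_1$ for its value, and $a_2$ for the largest value on the other orbits. Then $a_1\le1$ and $a_1a_2\le1/2$. Also $a_2\le\sqrt3/2$, because each non-diagonal orbit contains two lines at $60^\circ$ or at $45^\circ$. These bounds give $a_1+2a_2\le4/\sqrt3<5/2$, a contradiction.

The group $G(4,2,2)$ has three orbits, each of weight $1$, and any of them can be taken as diagonal. Choose the one with the largest value. The same three bounds hold. ∎

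## 4. Stabilizers

A *symplectic reflection* is a linear symplectic map of finite order whose fixed space has codimension two. The following criterion combines known results.

**Proposition 4.1.** *Let a finite group $\mathcal G$ act faithfully and symplectically on a projective symplectic manifold $Y$. If $Y/\mathcal G$ is birational to $X$, then every stabilizer $\mathcal G_y$ is generated by symplectic reflections of $T_yY$.*

*Proof.* A $\mathbb Q$-factorial terminalization of $Y/\mathcal G$ exists by [BCHM], and it is a minimal model of $X$. Every minimal model of a projective hyper-Kähler manifold is smooth ([Na]; see [GLR, §6]). So the germ of $T_yY/\mathcal G_y$ at the origin has a crepant resolution. By Verbitsky's theorem [V1], this forces $\mathcal G_y$ to be generated by symplectic reflections. See also Yamagishi's criterion, stated for germs in [Ga, §1]. ∎

We use it as in the computation by blocks in [AA, §8]. The blocks are now indexed by singular fibres.

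**Lemma 4.2.** *Let $S_1,\dots,S_n$ be projective K3 surfaces with isotrivial genus one fibrations over $\mathbb P^1$, all with the same critical values. Let $\mathcal G$ be a finite group of symplectic automorphisms of $\prod S_i$ that permutes the factors and acts on $(\mathbb P^1)^n$ through $\mathfrak S_n$. Let $T$ be the kernel of $\mathcal G\to\mathfrak S_n$. Suppose that no nontrivial element of $T$ acts on one factor only. If $(\prod S_i)/\mathcal G$ is birational to $X$, then $T=1$.*

*Proof.* Let $t=(t_i)\in T$, with $t_1\ne1$, say. A singular fibre has $H^1=0$ and Euler number at most $10$. So there are at least three singular fibres, and by the Lefschetz formula $t_i$ has a fixed point on each.

Choose a fixed point $y=(y_i)$ of $t$ with $y_1$ over one critical value and all the other $y_i$ over a second one. Then $\mathcal G_y$ preserves the first factor.

Suppose that a symplectic reflection in $\mathcal G_y$ acts nontrivially on $S_1$. It has no nonzero fixed vector in $T_{y_1}S_1$, so it acts trivially on the other factors. This is excluded by hypothesis. Thus the symplectic reflections in $\mathcal G_y$ do not generate $t$, contrary to Proposition 4.1. ∎

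## 5. The imprimitive groups

### 5.1. The base

**Proposition 5.1.** *Suppose that $G=G(e,p,n)$ and that $j_D>1$ for some $D$. Then $p=1$ and $Z=C^n$ with the standard action, where $C$ is a curve with $C/\mu_e=\mathbb P^1$. The $\omega_i$ are the pull-backs of one form $\omega_C$.*

*Proof.* If $j_D>1$, then $s_D$ has order at least $3$, so it is diagonal. Thus $e/p\ge3$. Since $\mu_e$ acts on the elliptic curve $E_D$, we have $e\in\{3,4,6\}$.

*Step 1: the curves.* By purity, each germ $\zeta$ is étale over the complement of the coordinate hyperplanes. It is therefore dominated by a cover $\zeta_i=t_i^N$. In particular, the germ $\{\zeta_1=0\}$ is irreducible at every point of $Z$.

Let $R\subset Z$ be a prime divisor fixed by a reflection in the first coordinate. The primitives of $\omega_1$ vanishing on $R$ glue to a function near $R$. By the irreducibility just noted, its zero set is exactly $R$, so its nearby level sets are compact. Hence $\omega_1$ vanishes on infinitely many divisors. By Jouanolou's theorem [J], it has a rational first integral.

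So $\omega_1=f_1^*\omega_C$ for a map $f_1:\tilde Z\dashrightarrow C$ with connected general fibre. This is a morphism, since $C$ has positive genus. It factors through $Z$ by Lemma 2.2.

The stabilizer in $G$ of the first axis acts on $C$. By Lemma 2.4, its subgroup $G(e,p,n-1)$ is generated by reflections that fix divisors of $Z$ on which $\omega_1\ne0$. These divisors dominate $C$, so the subgroup acts trivially and the action factors through $\mu_e$.

The translates of $f_1$ by $\mathfrak S_n$ now give an equivariant map $f:Z\to C^n$. It is finite by Lemma 2.2. It induces
$$g:B\to\mathrm{Sym}^n(C/\mu_e),\qquad \deg g=p\deg f .$$
As $B$ has no holomorphic $1$-forms, $C/\mu_e=\mathbb P^1$. We must prove that $\deg g=1$.

Let $Y$ be the quotient of $Z$ by the diagonal subgroup of $G$. It is an $\mathfrak S_n$-cover of $B$ with a finite map to $(\mathbb P^1)^n$. Each of its $n$ maps to $\mathbb P^1$ has connected fibres.

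*Step 2: the case $n=2$.* By Corollary 3.3, the double cover $Y\to\mathbb P^2$ is branched along a conic. So $Y$ is a quadric. A quadric cone has no morphism onto a curve, so $Y$ is smooth, and its two maps to $\mathbb P^1$ are its rulings. Hence $\deg g=1$.

*Step 3: the case $n\ge3$.* For $c\in\mathbb P^1$, let $H_c\subset\mathrm{Sym}^n\mathbb P^1$ be the hyperplane of divisors containing $c$. Every ramification divisor of $f$ is a ramification divisor of $\zeta$, so it is contracted by some $f_i$. There is therefore a finite set $\Sigma$ such that $Y$ is étale over $(\mathbb P^1\setminus\Sigma)^n$.

Put $\Pi=\pi_1(\mathbb P^1\setminus\Sigma)$. This equivariant cover corresponds to a subgroup $\Lambda\subset\Pi\wr\mathfrak S_n$ that maps onto $\mathfrak S_n$. By connectedness of the fibres, $\Lambda\cap\Pi^n$ maps onto each factor.

Since $B$ is simply connected, $\Lambda$ is generated by images of meridians. Each of these either lies in one factor $\Pi$ or is conjugate in $\Pi\wr\mathfrak S_n$ to a transposition. We argue as in the classification of imprimitive reflection groups [Co].

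After conjugating by an element of $\Pi^n$, we may assume that $\Lambda$ contains the simple transpositions. It is then generated by $\mathfrak S_n$ and by elements of the forms $(a,1,\dots,1)$ and $(a,a^{-1},1,\dots,1)$. So the elements $a$ with $(a,a^{-1},1,\dots,1)\in\Lambda$ generate $\Pi$. The identity
$$[(a,a^{-1},1),(b,1,b^{-1})]=([a,b],1,1)$$
shows that the normal subgroup $\Pi_0=\{a:(a,1,\dots,1)\in\Lambda\}$ has abelian quotient $Q$. It follows that $\Lambda$ is the kernel of the product map $\Pi\wr\mathfrak S_n\to Q$. Thus $g$ is Galois with group $Q$. It is branched only along the $H_c$, with index the order $k_c$ in $Q$ of a loop around $c$.

The metric $|\omega_C|^2$ descends to a flat metric on $\mathbb P^1$ with cone angles $2\pi\beta_c$. Apply Proposition 2.3 to the divisors over $H_c$. We get $k_c\beta_c\le1$ for all $c$, with strict inequality at the point below $R$.

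The numbers $2\pi k_c\beta_c$ are also the cone angles of the $Q$-cover of $\mathbb P^1$. By Gauss–Bonnet, that cover is rational. It therefore has at most three branch points.

The corresponding hyperplanes $H_c$ have a common point, since $n\geq3$. Because $B$ is smooth above this point, $Q$ is the direct product of their inertia groups. But the generators of these groups have product $1$. So $Q=1$. ∎

### 5.2. The total space

**Proposition 5.2.** *Suppose that $G=G(e,1,n)$ with $e\geq2$, and that $Z=C^n$ and $\omega$ are as in the conclusion of Proposition 5.1. Then $X$ is birational over $B$ to $S^{[n]}$, where $S$ is a K3 surface with an isotrivial genus one fibration.*

*Proof.* Let $\Sigma$ now be the branch set of $C\to\mathbb P^1$, and let $\Pi=\pi_1(\mathbb P^1\setminus\Sigma)$. The set $\mathcal D$ consists of the $H_c$ for $c\in\Sigma$ and of the discriminant. The latter has degree $2n-2$, so it has $\nu=1$ by Lemma 2.5. Hence $\phi$ factors through $\Pi\wr\mathfrak S_n$.

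Let $L_i$ be the intersection of $L$ with the $i$-th axis, and let $E_i\subset F$ be the corresponding curve. The first factor $\Pi$ acts on $F/E_1$ by translations, through a homomorphism $\psi$. The map $(a_1,\dots,a_n;w)\mapsto\sum\psi(a_i)$ defines a connected abelian cover of $B$. It is branched only along the $H_c$, with index $\nu_{H_c}$. By Lemma 2.5, $\psi=0$. The same holds for the other factors.

Let $\tilde\Gamma$ be the group of pairs formed by an element $\gamma\in\Pi\wr\mathfrak S_n$ and a lift of $\phi(\gamma)$ to $V$. It acts on $(\mathbb U\times\mathbb C)^n$, permuting the factors, where $\mathbb U$ is the universal cover of $\mathbb P^1\setminus\Sigma$. Let $\Gamma_i$ be the subgroup that acts on the $i$-th factor only. Since $\psi=0$, it maps onto $\Pi$, with kernel $L_i$.

Thus $(\mathbb U\times\mathbb C)/\Gamma_i$ is a flat $E_i$-bundle with finite monodromy. Let $S_i\to\mathbb P^1$ be its relatively minimal model. Near $c\in\Sigma$, it is the surface attached to $H_c$ by Proposition 2.3. So $\omega_C\wedge dw_i$ is holomorphic and nowhere zero on $S_i$, and the fibres over $\Sigma$ have positive Euler number. Hence $S_i$ is a K3 surface.

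The group $\mathcal G=\tilde\Gamma/\prod\Gamma_i$ is an extension of $\mathfrak S_n$ by $T=L/\bigoplus L_i$. It acts regularly on $\prod S_i$, since birational maps between K3 surfaces are isomorphisms. The quotient is birational to $X$. By the definition of the $L_i$, no nonzero element of $T$ acts on one factor only. Lemma 4.2 gives $T=0$.

So $F=\prod E_i$ and $\mathcal G=\mathfrak S_n$. A transposition that fixes the index $1$ acts on $S_1$ by a translation along the fibres. This translation is trivial, because $\nu=1$ on the discriminant. The quotient is therefore $\mathrm{Sym}^nS_1$. ∎

**Remark 5.3.** For $e=2,3,4$, the group $G(e,1,n)$ has two root lattices, the coordinate lattice and its sublattice defined by a congruence on the sum of the coordinates [AA, §8.1]. The proof shows that the fibre is always given by the first, for the decomposition of $V$ defined by $Z=C^n$.

## 6. The symmetric and exceptional groups

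### 6.1. The symmetric groups

Let $\mathsf A_n$ denote the root lattice of $\mathfrak S_{n+1}$.

**Proposition 6.1.** *Suppose that $G=\mathfrak S_{n+1}$ and $Z=E'\otimes\mathsf A_n$ for an elliptic curve $E'$. Then $X$ is birational over $B$ to $K_n(J)$, for an abelian surface $J$ fibred over $E'$.*

*Proof.* The set $\mathcal D$ consists of one divisor, of degree $2n+2$. It has $\nu=1$ by Lemma 2.5. So $Z'\to Z$ is étale, and $Y=(Z'\times F)/(\Gamma\cap F)$ is an abelian variety with $Y/G$ birational to $X$. Moreover, each transposition has a fixed point on $Y$.

Lift the $n$ simple transpositions to affine reflections of the universal cover $\mathbb C^2\otimes\mathsf A_n$ of $Y$. Their fixed spaces meet in a point, which we take as origin. Let $\mathcal L$ be the period lattice, and let $c$ be a Coxeter element.

For $\lambda\in\mathcal L$, the map $y\mapsto cy+\lambda$ has a fixed point. By Proposition 4.1, it is a product of affine reflections in $\mathcal L\rtimes G$. So $\mathcal L$ is generated by its intersections with the planes $\mathbb C^2\otimes r$, where $r$ is a root.

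All roots are conjugate, so these intersections are $\mathcal L_0\otimes r$ for a single lattice $\mathcal L_0$. Hence $Y=J\otimes\mathsf A_n$ with $J=\mathbb C^2/\mathcal L_0$. Up to a translation, the equivariant map $Y\to Z$ comes from a homomorphism $J\to E'$. ∎

### 6.2. The groups $G_{25}$, $G_{26}$ and $G_{32}$

**Lemma 6.2.** *If $\pi$ has a rational section, then all $\nu_D=1$, the lattice $L$ is generated by roots, and some line bundle on $X$ has class $2\theta$ on $F$.*

*Proof.* The first assertion holds because $\Gamma=G$.

Let $L'$ be generated by the roots in $L$. Then $G$ acts trivially on $L/L'$, so $V/L'\to F$ induces a connected Galois étale cover of $\pi^{-1}(B^\circ)$. Each curve $E_D$ lifts isomorphically to $V/L'$. The cover therefore splits over the surfaces $S$ of Proposition 2.3, minus their central fibres. So it is unramified in codimension one, and $L=L'$.

Finally, $\theta$ is a polarization of the generic fibre defined over $\mathbb C(B)$. The pull-back of the Poincaré bundle by its graph has class $2\theta$ and extends to $X$. ∎

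**Proposition 6.3.** *If $\pi$ has a rational section, then $G$ is not $G_{25}$, $G_{26}$ or $G_{32}$.*

*Proof.* Let $\mathcal E$ be the ring of Eisenstein integers. A positive $\mathcal E$-valued Hermitian form on an $\mathcal E$-lattice $L$ defines a polarization. Its determinant is $\chi$, and the norm of a primitive root is the corresponding $\ell$. We rederive the root lattices we need; they appear in [Ne].

Let $G=G_{25}$ or $G_{32}$. All root lines are conjugate, so each meets $L$ in $\mathcal Er$, and we may give all these $r$ norm $3$. The Coxeter diagram is a chain. For adjacent simple roots, $(1-s_i)r_j$ has norm $3$, so it is a unit multiple of $r_i$. Hence the simple roots span a $G$-stable lattice, which is $L$.

The Gram determinants of the chains satisfy $d_k=3d_{k-1}-3d_{k-2}$, and so equal $3,6,9,9$. Thus $\chi=9$ and $\rho=(n+1)/3$.

Put $y=x+\rho$. By Lemma 6.2, $P$ takes integer values on an arithmetic progression of step $2$. By continuity, it takes values in the $3$-adic integers $\mathbb Z_3$ for $y$ in some coset $y_0+\mathbb Z_3$.

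*The group $G_{25}$.* For $n=3$, (R1) determines $P$:
$$P(x)=(x+\rho)\Bigl(\frac\chi6\,x(x+2\rho)+\frac4\rho\Bigr).\tag{3}$$
Here this reads $P=\frac32y^3+\frac13y$. The difference of its values at $y_0+1$ and $y_0-1$ is $9y_0^2+\frac{11}3$. The valuation of $9y_0^2$ cannot be $-1$, so this number is not in $\mathbb Z_3$.

*The group $G_{32}$.* Here $P=\frac38y^4+cy^2+d$.

If $y_0\notin\mathbb Z_3$, then $y^2$ runs through $y_0^2+y_0\mathbb Z_3$. The second difference of $P$ in the variable $y^2$, with step $y_0$, is $\frac34y_0^2$. This is not in $\mathbb Z_3$.

If $y_0\in\mathbb Z_3$, the values at $y=0,1$ show that $c,d\in\mathbb Z_3$. The value at $x=0$ is then $\frac{625}{216}+\frac{25}9c+d$, which has valuation $-3$. But it must equal $5$.

*The group $G_{26}$.* It is generated by $G(3,1,3)$ and a reflection of order $3$ with root $(1,1,1)$. After scaling, the roots of the reflections of order $3$ generate
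$$L_a=\{v\in\mathcal E^3: v_1\equiv v_2\equiv v_3 \bmod\sqrt{-3}\}.$$
Write $L\cap\mathbb C(1,-1,0)=I\cdot(1,-1,0)$. Applying $1-s$ for a transposition and for a diagonal reflection gives $\sqrt{-3}\,\mathcal E\subset I\subset\mathcal E$. So $L$ is $L_a$ or
$$L_b=\{v\in\mathcal E^3:v_1+v_2+v_3\equiv0\bmod\sqrt{-3}\}.$$

The orbit of order $3$ has degree $3$ in both cases. Let $\ell$ and $\kappa\in\{1,2,3\}$ be the degree and the weight of the orbit of order $2$. Then $\rho=\kappa/\ell+(4-\kappa)/3$. We evaluate (3) on the divisor $M$ of Lemma 3.2:

| $L$ | $\chi$ | $\ell$ | $\kappa$ | $\rho$ | $x(M)$ | $P(x(M))$ |
|---|---|---|---|---|---|---|
| $L_a$ | 9 | 6 | 1 | $7/6$ | $-1/3$ | $85/42$ |
| $L_a$ | 9 | 6 | 2 | $1$ | $-2/3$ | $8/9$ |
| $L_a$ | 9 | 6 | 3 | $5/6$ | $-1$ | $-19/30$ |
| $L_b$ | 3 | 2 | 1 | $3/2$ | $-1$ | $5/6$ |
| $L_b$ | 3 | 2 | 2 | $5/3$ | $-2$ | $-16/45$ |
| $L_b$ | 3 | 2 | 3 | $11/6$ | $-3$ | $-91/66$ |

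The last column is the Euler characteristic of $\mathcal O_X(M)$, and it is never an integer. ∎

## 7. Classification

**Theorem 7.1.** *Let $\pi:X\to\mathbb P^n$, with $n\ge2$, be an isotrivial Lagrangian fibration of a projective hyper-Kähler manifold. Suppose that its monodromy is not $G_{25}$, $G_{26}$ or $G_{32}$. This holds whenever $\pi$ has a rational section, and whenever $n\neq3,4$. Then $X$ is birational over $\mathbb P^n$ to one of the following.*

| manifold | surface | monodromy |
|---|---|---|
| $S^{[n]}$ | a K3 surface $S$ with an isotrivial genus one fibration | $G(e,1,n)$, $e=2,3,4,6$ |
| $K_n(J)$ | an abelian surface $J$ fibred over an elliptic curve | $\mathfrak S_{n+1}$ |

*If the monodromy is one of the three excluded groups, then $X$ is not deformation equivalent to a Hilbert scheme of a K3 surface, a generalized Kummer variety, or one of O'Grady's manifolds.*

*Proof.* The three groups have rank $3$ or $4$, and Proposition 6.3 excludes them when there is a rational section.

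Suppose first that all $j_D=1$. By Lemma 2.2 and purity, $\zeta$ is étale everywhere. So $Z$ is smooth with trivial cotangent bundle, and hence is an abelian variety. The group $G$ acts without translations, is generated by elements with fixed points, and has quotient $\mathbb P^n$. By [AL2] it has a fixed point. By [AL1, ALQ] there are then three possibilities:

- $Z=C^n$ for an elliptic curve $C$, with $G=G(e,1,n)$;
- $Z=E'\otimes\mathsf A_n$, with $G=\mathfrak S_{n+1}$;
- $n=2$, with $G=G(4,2,2)$.

Propositions 5.2 and 6.1 treat the first two, and Corollary 3.3 excludes the third.

Suppose next that some $j_D>1$. Then $G$ contains a reflection of order at least $3$. If $G$ is imprimitive, apply Propositions 5.1 and 5.2. If it is primitive, then $n\ge3$ by Corollary 3.3. By the Shephard–Todd classification, $G$ is then $G_{25}$, $G_{26}$ or $G_{32}$.

For the last assertion, apply (2) to the orbit with the smallest $\ell$. It contains $n$ unit roots with the following Gram determinant:

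- $1/3$, for reflections of order $3$ in rank $3$;
- $3/8$, for reflections of order $2$ in $G_{26}$;
- $1/9$, for $G_{32}$.

Since $\rho\le(n+1)/\ell$, we get $\chi\rho^3\le24$ for $n=3$ and $\chi\rho^4\le625/9$ for $n=4$.

By Proposition 3.1, $\chi\rho^n$ is a deformation invariant. The known Riemann–Roch polynomials [RO] give $((n+3)/2)^n$ for Hilbert schemes, $(n+1)^{n+1}/2^n$ for Kummer varieties, and $32$ for O'Grady's sixfold. All of these exceed the bounds. ∎

**Corollary 7.2.** *Let $X$ be a compact hyper-Kähler manifold, not necessarily projective, with an isotrivial Lagrangian fibration over $\mathbb P^n$. If $\dim X\ne6,8$, then $X$ is of $K3^{[n]}$ type or of generalized Kummer type. In no case is $X$ of type OG6 or OG10.*

*Proof.* The degenerate twistor deformations [V2], with periods $\sigma+th$, preserve the base and the fibres. They are Kähler for small $t$. A rational class close to a Kähler class becomes of type $(1,1)$ for some small $t$, and that deformation is projective [Hu]. Apply Theorem 7.1, and the fact that birational hyper-Kähler manifolds are deformation equivalent [Hu]. ∎

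**Remark 7.3.** We do not know whether $G_{25}$, $G_{26}$ or $G_{32}$ occurs for a fibration without a rational section. The section enters our proof only through the three conclusions of Lemma 6.2.
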